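\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{addendum}[subsubsection]{Addendum}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{subsection}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\UU{{\mathbb U}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\KN{K_{\mathrm{Noe}}}
\def\trans{{\mathrm{trans}}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\Nm}{Norm}
\DeclareMathOperator{\Res}{Res}

\title[Noetherian functions over $p$-adic fields]{Noetherian functions over $p$-adic fields:\\ B\'ezout bounds and Wilkie's conjecture}
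\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic analogue of Wilkie's conjecture in all dimensions. If a set is definable over a finite extension of $\QQ_p$ by means of the exponential function, or more generally by means of Noetherian functions (local solutions of polynomial systems of differential equations), then its transcendental part has at most $c(g\log H)^\kappa$ points of degree at most $g$ and height at most $H$. The main step is a $p$-adic counterpart of Khovanskii's theorem: the number of isolated zeros of a system of Noetherian functions is bounded by a polynomial in the degree, uniformly in the coefficients and in $p$. The differential equations are not required to be triangular.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

One purpose of tame non-archimedean geometry is to count rational points as successfully as one does in o-minimal structures. Over the reals, the counting results come at two levels. The theorem of Pila and Wilkie \cite{PW} bounds the number of rational points of height at most $H$ on the transcendental part of a definable set by $c_\varepsilon H^\varepsilon$. Wilkie conjectured that a power of $\log H$ suffices for sets defined with the exponential function. This was proved by Binyamini and Novikov \cite{BN} for restricted elementary functions, and by Binyamini, Novikov and Zak \cite{BNZ} for $\RR_{\exp}$ and for restricted Pfaffian functions.

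Over $p$-adic fields, the first level was reached for subanalytic sets in \cite{CCL,CFL}, and for curves in Hensel minimal structures by Cluckers, Halupczok, Rideau-Kikuchi and Vermeulen \cite{CHRV}; see also the survey \cite{Cl}. In this paper we reach the second level.

The functions we allow are polynomials in $x=(x_1,\dots,x_n)$ and in analytic functions $f_1,\dots,f_m$ satisfying
\[
\partial f_i/\partial x_h=P_{ih}(x,f_1,\dots,f_m)
\]
for polynomials $P_{ih}$. Such functions are called Noetherian. Locally they include the exponential, abelian logarithms, iterated Coleman integrals and $p$-adic period maps. Let $K$ be a finite extension of $\QQ_p$, and let $X\subset K^n$ be given by any first order formula involving Noetherian functions on compact domains. Theorem~\ref{thm:wilkie} says that
\[
\#X^\trans(g,H)\le c\,(g\log H)^\kappa ,
\]
where the left side counts the points of degree at most $g$ and height at most $H$ on the transcendental part of $X$. The bound is uniform in definable families. For general subanalytic sets it fails, so Hensel minimality alone does not imply it.

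The real proofs rest on Khovanskii's bound \cite{Kho} for the number of solutions of Pfaffian systems, which comes from Rolle's theorem. Such a bound was the missing ingredient over $p$-adic fields, where interpolation by a hypersurface of polylogarithmic degree was already available \cite{CCL,CFL,BK}. Binyamini, Cluckers and Novikov \cite{BCN} prove Wilkie-type bounds for Pfaffian and Noetherian germs over complex Laurent series and ask for a theory over $\QQ_p$, and Binyamini and Kato \cite{BK} propose polylogarithmic counting as a goal in rigid geometry. Explicit $p$-adic zero estimates exist for exponential polynomials in one variable \cite{Rob}, for abelian integrals on curves \cite{Col,KRZB} and for sparse polynomial systems \cite{Roj}, and computable bounds appear in \cite{Mar}. To our knowledge, no bound polynomial in the degree was known even for general systems of exponential polynomials in two variables.

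Theorem~\ref{thm:bezout} gives such a bound for all Noetherian systems. It has no triangularity assumption, in contrast to \cite{Kho}. It also involves neither the heights of the coefficients nor the distance to a degenerate locus, in contrast to the complex estimates for foliations in \cite{Bin}.

Here is the idea. The graph of $f$ is a fiber of an analytic map $F$, given by first integrals. Although $dF$ is transcendental, its norm is the norm of a tuple of polynomial $1$-forms. We cut an algebraic variety down to a curve by generic linear combinations of the components of $F$. Wherever $|F|$ varies along this curve, it agrees with an algebraic quantity up to a factor which is polynomial in the unknown number of zeros. Taking logarithms, we bound the number of zeros in one polydisc in terms of the \emph{logarithm} of the number of zeros in a slightly larger one. Since all these numbers are finite, an absolute bound follows.

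\subsection{}

Section~\ref{sec:zeros} proves the B\'ezout bound. Comparing the slopes of a function with those of its differential is an idea from Coleman \cite{Col} and Katz, Rabinoff and Zureick-Brown \cite{KRZB}. The way we remove the logarithmic term is modelled on Borel's growth lemma in Nevanlinna theory.

Section~\ref{sec:definable} describes the definable sets in terms of functions to which the bound applies. We follow the elimination method of Denef and van den Dries \cite{DvdD}, combined with van den Dries' use of existentially definable Weierstrass systems \cite{vdD}. Related $p$-adic results are in \cite{Mar,AS}. As in \cite{CHRV}, we work with an equicharacteristic zero coarsening in a saturated model.

Section~\ref{sec:counting} contains the counting theorem, and Section~\ref{sec:questions} lists some problems which remain.

\section{Zeros of Noetherian functions}\label{sec:zeros}

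Throughout, $p$ is a prime, $|p|=1/p$, and $\UU$ is a complete algebraically closed extension of $\CC_p$ with value group $\RR_{>0}$ and uncountable residue field. We state the two main results of this section in \ref{ssec:statements} and prove them in \ref{ssec:proofs}.

\subsection{Basic terminology}\label{ssec:term}

Tuples carry the sup-norm, and $\cO_k$ is the valuation ring of a subfield $k\subset\UU$. A \emph{small field} is a complete algebraically closed field $k$ with $\CC_p\subset k\subset\UU$ which has a countable dense subset. Its value group and residue field are countable. For a finite tuple $a$, let $k_a$ be the smallest small field containing $k$ and $a$.

A tuple $a$ of nonzero elements is \emph{free} over $k$ if $|\sum c_\beta a^\beta|=\max|c_\beta a^\beta|$ for all polynomials over $k$. It is \emph{generic} if moreover all its entries have norm $1$; this means that their residues are algebraically independent over the residue field of $k$. Free elements of any given positive norm exist. If $\ell$ is generic, then $|k_\ell^\times|=|k^\times|$. If $\gamma\neq0$ and $|\gamma|\notin|k^\times|$, then $\gamma$ is free and $k_\gamma$ has the same residue field as $k$. If $\ell$ is generic over $k$ and an element $\gamma$ is free over $k_\ell$, then $(\ell,\gamma)$ is free over $k$ and $\ell$ is generic over $k_\gamma$. Linear forms are called generic if the tuple of all their coefficients is.

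For $r\in p^\QQ$, put $D^N(r)=\{z\in\UU^N\mid |z|\le r\}$. An \emph{analytic set} in $D^N(r)$ is the zero set of finitely many power series converging on $D^N(r)$. We use the dimension theory of such sets and the following standard facts; see \cite{BGR,Con}.

\begin{itemize}
\item[(R1)] The irreducible components of an analytic set defined over a small field $k$ are defined over $k$. The isolated points are the components of dimension $0$. A function which vanishes near a point of an irreducible set vanishes on all of it. A finite analytic set defined over a complete field $E$ consists of points algebraic over $E$ and is stable under conjugation over $E$.
\item[(R2)] If $Y\subset D^N(1)$ has pure dimension $j$, then after a coordinate change in $\mathrm{GL}_N(\cO_{\CC_p})$, the reduced algebra of $Y$ is finite and torsion free over the Tate algebra in $z_1,\dots,z_j$. (Linear changes suffice because the residue field of $\CC_p$ is infinite.) If $\delta$ is its rank, the fibers of $Y\to D^j(1)$ have exactly $\delta$ points outside the zero set of a nonzero discriminant.
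\item[(R3)] If $Y$ has pure dimension $j$ and an analytic map $Y\to\UU^j$ has an isolated zero, then this map has rank $j$ at some smooth point of $Y$.
\end{itemize}

We also fix equations for algebraic varieties. Let $W\subset\AA^N$ be irreducible over a field of characteristic zero, of dimension $j$ and degree at most $d$. Order the coordinates so that $z_1,\dots,z_j$ are algebraically independent on $W$. For $i>j$ let $q_i$ be the irreducible relation between $z_1,\dots,z_j,z_i$ on $W$, and put
\begin{equation}\label{eq:Delta}
\Delta_W=\prod_{i>j}\partial q_i/\partial z_i .
\end{equation}
Then $\deg q_i\le d$, and $\Delta_W$ does not vanish identically on $W$. Near a point of $W$ with $\Delta_W\ne0$, the variety $W$ is smooth and coincides with the zero set of the $q_i$.

\subsection{B\'ezout bounds}\label{ssec:statements}

\begin{defn}[Noetherian functions]
A \emph{Noetherian chain} of degree $\alpha$ is a tuple $f=(f_1,\dots,f_m)$ of convergent power series over $\UU$ in $x=(x_1,\dots,x_n)$ such that
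\[
\partial f_i/\partial x_h=P_{ih}(x,f)
\]
for polynomials $P_{ih}\in\UU[x,y]$ of degree at most $\alpha$. A \emph{Noetherian germ} is a polynomial in $x$ and in such a chain. The chain is \emph{normalized} if $f(0)=0$ and the $P_{ih}$ have coefficients in $\cO_\UU$.
\end{defn}

For any chain $f$, the chain $f(\varepsilon x)-f(0)$ is normalized for all small $\varepsilon\ne0$. Put $r_p=p^{-1/(p-1)}$, so that $|\beta!|\ge r_p^{\beta_1+\dots+\beta_n-1}$ for nonzero $\beta\in\NN^n$. All derivatives at $0$ of a normalized chain lie in $\cO_\UU$. Hence, for $r<r_p$, the chain converges on $D^n(r)$ and maps it into $D^m(r)$.

\begin{thm}[B\'ezout bound]\label{thm:bezout}
For all $N,\alpha\ge1$ and $0<\rho<1$ there is a constant $c$, independent of $p$, with the following property. Let $f$ be a normalized chain of degree $\alpha$ with $n+m=N$, and let $r\le\rho r_p$. Let $G_1,\dots,G_s\in\UU[x,y]$ have degree at most $d$, where $d\ge1$. Then the system
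\[
G_1(x,f(x))=\dots=G_s(x,f(x))=0
\]
has at most $c\,d^{\kappa}$ isolated solutions in $D^n(r)$, where $\kappa=4^{N+1}N$.
\end{thm}

\begin{example}
The functions $\exp(x_i)-1$ form a normalized chain, so the theorem applies to all systems of polynomials in $x_1,\dots,x_n,\exp x_1,\dots,\exp x_n$. Here $r_p$ is the radius of convergence. The margin $\rho$ cannot be dropped: for odd $p$, the Newton polygon shows that $\exp x=1+x$ has at least $p-1$ solutions with $|x|<r_p$.
\end{example}

We deduce Theorem~\ref{thm:bezout} from a statement without differential equations.

\begin{defn}
Let $F\colon D^N(R)\to\UU^m$ be analytic, let $W\subset\UU^N$ be algebraic, and let $\Omega=(\omega_i)_i$ be a finite tuple of $1$-forms with polynomial coefficients. We say that $\Omega$ \emph{controls $F$ on $W$} if
\[
|dF_z(v)|=|\Omega_z(v)|\qquad\text{for all } z\in W\cap D^N(R)\text{ and } v\in\UU^N .
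\]
\end{defn}

\begin{thm}[Controlled maps]\label{thm:controlled}
Let $W\subset\UU^N$ be irreducible of dimension $j$, and let $\Omega$ control $F\colon D^N(R)\to\UU^m$ on $W$. Suppose that $W$ and the coefficients of $\Omega$ have degree at most $d$, and that $r\le\rho R$ with $\rho<1$. Then $F$ has at most $c\,d^{\kappa_j}$ isolated zeros on $W\cap D^N(r)$, where $\kappa_j=(4^{j+1}-4)/3$ and $c$ depends only on $N$ and $\rho$.
\end{thm}

\subsection{Derivations and generic sections}

Our first lemma bounds the effect of wild ramification on a derivation. Estimates of this kind go back to Dwork and Robba \cite{DR}. What matters for us is that the loss is polynomial in the degree.

\begin{lem}[Extending derivations]\label{lem:der}
Let $E$ be a complete field with $\CC_p\subset E\subset\UU$, and let $\partial$ be a derivation of $E$ with $|\partial x|\le|x|$ for all $x$. Its extension to the algebraic closure of $E$ satisfies
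\[
|\partial y|\le[E(y):E]^2\,|y| .
\]
\end{lem}

\begin{proof}
For an algebraic extension $L$ of $E$, let $n(L)$ be the supremum of $1$ and all $|\partial y|/|y|$ with $y\in L^\times$.

If $L/E$ is finite and unramified, then $L=E(u)$ for a root $u$ of a monic polynomial over $\cO_E$ with irreducible separable reduction. Differentiating this equation gives $|\partial u|\le1$. The powers of $u$ below $[L:E]$ form an orthonormal basis, so $n(L)=1$.

Now let $L'/L$ be cyclic of prime degree $q$. Write $L'=L(u)$ with $u^q\in L$; then $|\partial u/u|\le n(L)/|q|$. Let $y=\sum_{i<q}y_iu^i$ with $y_i\in L$. Each $qy_iu^i$ is a sum of conjugates of $y$ multiplied by roots of unity, so $|y_iu^i|\le|y|/|q|$. Therefore $n(L')\le n(L)/|q|^2$.

The maximal tame extension $E^t$ is a union of towers of such extensions with $q\ne p$ over the maximal unramified one, so $n(E^t)=1$. The absolute Galois group of $E^t$ is pro-$p$. Hence $E^t(y)/E^t$ is a tower of $e$ cyclic extensions of degree $p$ with $p^e\le[E(y):E]$, and $n(E^t(y))\le p^{2e}$.
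\end{proof}

In particular, $\partial$ is continuous on each finite extension of $E$. So if $z\in D^N(r)$ is algebraic over $E$, and $h$ is a series converging on $D^N(r)$ whose coefficients lie in $E$ and are killed by $\partial$, we have the chain rule $\partial(h(z))=dh_z(\partial z)$.

\begin{lem}[Generic sections]\label{lem:generic}
Let an analytic set $Y\subset D^N(r)$ of pure dimension $j$ and an analytic map $F\colon D^N(r)\to\UU^m$ be defined over a small field $k$. Let $\ell_1,\dots,\ell_i$ be linear forms generic over $k$. Then each component of $\{z\in Y\mid \ell_1F=\dots=\ell_iF=0\}$ has dimension at least $j-i$, with equality unless $F$ vanishes on it.
\end{lem}

\begin{proof}
A component of $Y$ on which $F$ does not vanish has a $k$-rational point with $F\ne0$, and $\ell_1F\ne0$ at that point. The case $i=1$ thus follows from Krull's theorem. Now repeat the argument over $k_{\ell_1}$.
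\end{proof}

\subsection{A substitute for Rolle's theorem}\label{ssec:rolle}

In this subsection, $Z\subset D^N(1)$ is an analytic set of pure dimension $1$ over a small field $k$, and $A$ is its reduced algebra over $k$. We fix a linear form $t$ as in (R2), so that $A$ is free of some rank $\delta$ over the principal ideal domain $k\langle t\rangle$. Norms are taken with respect to this extension.

Call a real number $s<0$ \emph{irrational} if $\exp(s)\notin|k^\times|$; this excludes countably many values. For each such $s$ choose $\tau\in\UU$ with $|\tau|=\exp(s)$, and put $Z_s=\{z\in Z\mid t(z)=\tau\}$. This set has exactly $\delta$ points and meets each component of $Z$. Its points are not $k$-rational, and they have degree at most $\delta$ over the completion of $k(\tau)$. So a nonzero value $\lambda=|g(z)|$, with $g\in A$ and $z\in Z_s$, lies in $|k^\times|\exp(\sigma s)$ for a unique $\sigma\in\QQ$. For any $\lambda$ of this form we call $\sigma$ the \emph{slope} $\slope\lambda$.

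Call a tuple $g=(g_i)_i$ in $A$ \emph{admissible} if it has finitely many common zeros on $Z$. For such $g$, write $\Nm(\sum X_ig_i)=\sum c_{\beta,h}X^\beta t^h$ and put
\[
u_g(s)=\max_{\beta,h}\,(\log|c_{\beta,h}|+hs)\qquad(s\le0).
\]
This function is convex and nondecreasing, and it is piecewise affine on compact intervals. For irrational $s$ we have
\begin{equation}\label{eq:slopes}
u_g(s)=\sum_{z\in Z_s}\log|g(z)|,\qquad u_g'(s)=\sum_{z\in Z_s}\slope|g(z)| .
\end{equation}
The first equality is Gauss's lemma. For the second, note that the maximum is attained for only one $h$, and that this $h$ is both $u'_g(s)$ and the slope of $\exp u_g(s)$.

For a single $g\in A$, put $\chi_g(t,X)=\Nm(X-g)=\sum c_{i,h}X^it^h$. For $s\le0$, let $\nu_g(s)$ be the largest number of zeros of $\chi_g(t,\gamma)$ in $|t|\le\exp(s)$, counted with multiplicity, as $\gamma$ runs over the elements free over $k$. For a given $\gamma$, this number is the largest $h$ which attains the maximum in
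\begin{equation}\label{eq:newton}
\max_{i,h}\,(\log|c_{i,h}|+i\log|\gamma|+hs).
\end{equation}
It is therefore the number of zeros of one of the finitely many nonzero series $\sum_hc_{i,h}t^h$ in that disc. So $\nu_g$ is finite and nondecreasing. If $\lambda\in k^\times$ and $|\gamma|=|\lambda|$, then \eqref{eq:newton} equals $u_{(g,\lambda)}(s)$.

\begin{lem}\label{lem:valence}
The following hold for $g\in A$.
\begin{enumerate}
\item If $g$ has finitely many zeros on $Z$, at most $\nu_g(s)$ of them satisfy $|t|\le\exp(s)$.
\item $\nu_g(0)$ is the largest number of points of $Z$ with $g=\gamma$, for $\gamma$ free over $k$.
\item If $s$ is irrational, $z\in Z_s$ and $g(z)\neq0$, then $-\nu_g(0)\le\slope|g(z)|\le\nu_g(0)$.
\end{enumerate}
\end{lem}

\begin{proof}
The zeros of a norm count the zeros of the function, with multiplicities. For (1), note that $\chi_g(t,\gamma)$ has as many zeros in the given disc as $\chi_g(t,0)$ when $|\gamma|$ is small.

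(2) The singular points of $Z$, together with the critical points of $g$ on the components where $g$ is not constant, form a finite set defined over $k$. As $\gamma\notin k$, all zeros of $g-\gamma$ are simple.

(3) We may assume $|g(z)|\notin|k^\times|$. Choose $\lambda,\lambda'\in k^\times$ with $|\lambda|<|g(z)|<|\lambda'|$, such that $|g|$ takes no other value in $[|\lambda|,|\lambda'|]$ on $Z_s$. By \eqref{eq:slopes}, the difference $u'_{(g,\lambda)}(s)-u'_{(g,\lambda')}(s)$ is a positive integer multiple of $\slope|g(z)|$. Both of its terms lie in $[0,\nu_g(0)]$.
\end{proof}

\begin{prop}[Rolle estimate]\label{prop:rolle}
Let $\varphi\in A$ have finitely many zeros, and let $a$ and $b$ be admissible tuples. Let $M\ge\delta$ satisfy $\nu_g(0)\le M$ for all entries $g$ of $a$ and $b$. Put $\Theta=|t|\,|a|/|b|$, and suppose that for all irrational $s$ and all $z\in Z_s$,
\begin{align}
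\Theta(z)&\le\delta^2|\varphi(z)|,\label{eq:upper}\\
|\varphi(z)|&\le\nu_\varphi(s)^2\,\Theta(z)\qquad\text{if }\slope|\varphi(z)|\ne0.\label{eq:lower}
\end{align}
Then $\nu_\varphi(-\sigma)\le49M^2/\sigma^2$ for $0<\sigma\le1$.
\end{prop}

\begin{proof}
Fix $s_0<s_1<0$ and put $\nu=\max(1,\nu_\varphi(s_1))$. Choose $\eta\in k$ with $1/(2\nu^2)\le|\eta|<1/\nu^2$. For $\lambda\in k^\times$, put $\Phi=\max(|\varphi|,|\lambda|)$ and
\[
\psi=u_{(ta,\ \eta\varphi b,\ \eta\lambda b)}-u_b-u_{(\varphi,\lambda)} .
\]
For irrational $s$ we have
\[
\psi(s)=\sum_{z\in Z_s}\log\max\big(\Theta(z)/\Phi(z),|\eta|\big).
\]
By \eqref{eq:upper} and continuity, $\psi$ takes its values in $[\delta\log|\eta|,\,2\delta\log\delta]$.

Let $s\in(s_0,s_1)$ be irrational, and let $S$ be the set of $z\in Z_s$ with $\Theta(z)>|\eta|\Phi(z)$. If $\slope\Phi(z)\ne0$, then $\Phi(z)=|\varphi(z)|$, and \eqref{eq:lower} gives $z\in S$. Hence the slopes of $\Phi$ cancel in the sum of the two derivatives below, and Lemma~\ref{lem:valence}(3) gives
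\[
u'_{(\varphi,\lambda)}(s)+\psi'(s)=\sum_{z\in S}\slope\Theta(z)\le\delta(1+2M)\le3M^2 .
\]
Integrating, we obtain
\[
\frac{u_{(\varphi,\lambda)}(s_1)-u_{(\varphi,\lambda)}(s_0)}{s_1-s_0}\le3M^2+\frac{M\log(2M^2\nu^2)}{s_1-s_0}.
\]
Since $|k^\times|$ is dense in $\RR_{>0}$, the same bound holds for the function \eqref{eq:newton} attached to $\varphi$ and any value of $|\gamma|$. By convexity,
\begin{equation}\label{eq:growth}
\nu_\varphi(s_0)\le3M^2+\frac{M\log(2M^2\nu^2)}{s_1-s_0}.
\end{equation}

Let $Q$ be the supremum of $1$ and all $\sigma^2\nu_\varphi(-\sigma)$ for $0<\sigma\le1$. It is finite because $\nu_\varphi(0)$ is. Apply \eqref{eq:growth} with $s_0=-\sigma$ and $s_1=-\sigma/2$, so that $\nu\le4Q/\sigma^2$. This gives
\begin{align*}
\sigma^2\nu_\varphi(-\sigma)&\le3M^2+2M\sigma\log(32M^2Q^2\sigma^{-4})\\
&\le3M^2+2M(5+2\log M+2\log Q)\le17M^2+4M\sqrt Q .
\end{align*}
Thus $Q\le17M^2+4M\sqrt Q$, which implies $\sqrt Q\le7M$.
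\end{proof}

\subsection{Proofs of Theorems \ref{thm:bezout} and \ref{thm:controlled}}\label{ssec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:controlled}]
Let $k$ be a small field over which $W$, $F$ and $\Omega$ are defined, and let $\ell=(\ell_1,\dots,\ell_j)$ be linear forms on $\UU^m$ which are generic over $k$. We show by induction on $j$, for all such data, that
\begin{equation}\label{eq:system}
\{z\in W\cap D^N(r)\mid\ell_1F(z)=\dots=\ell_jF(z)=0\}
\end{equation}
has at most $c_j(N,\rho)\,d^{\kappa_j}$ isolated points. This suffices, since by Lemma~\ref{lem:generic} the isolated zeros of $F$ are among them. The case $j=0$ is trivial, so let $j\ge1$, and assume that \eqref{eq:system} has an isolated point. After scaling the coordinates, we may assume that $r\le\rho^{1/3}$ and $R\ge\rho^{-1/3}$.

Let $Z$ be the union of those components of
\[
\{z\in W\cap D^N(1)\mid\ell_1F=\dots=\ell_{j-1}F=0\}
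\]
on which $F$ does not vanish identically, and put $\varphi=\ell_jF$. By Lemma~\ref{lem:generic}, $Z$ has pure dimension $1$, the function $\varphi$ has finitely many zeros on $Z$, and the isolated points of \eqref{eq:system} are among these zeros. The same lemma shows that $Z$ has finite intersection with each proper subvariety of $W$ defined over $k$.

We use Subsection~\ref{ssec:rolle} for $Z$ over the field $k_\ell$. Recall that $t$ has coefficients in $\cO_{\CC_p}$. Put
\[
M=c_{j-1}(N,\rho^{1/3})\,(Nd^2)^{\kappa_{j-1}+1}.
\]

\medskip\noindent\emph{Claim 1.} We have $\delta\le M$, and $\nu_g(0)\le M$ for each $g\in k[z]$ of degree at most $Nd$.
\medskip

Let $\gamma$ be free over $k_\ell$. The set $W\cap\{g=\gamma\}$ has at most $Nd^2$ components, each of dimension $j-1$ and degree at most $Nd^2$. They are defined over $k_\gamma$, over which $\ell_1,\dots,\ell_{j-1}$ are generic, and $\Omega$ controls $F$ on them. A point of $Z$ with $g=\gamma$ is not $k_\ell$-rational, so $F\ne0$ there. By Lemma~\ref{lem:generic}, it is an isolated solution of $\ell_1F=\dots=\ell_{j-1}F=0$ on one of these components. By induction there are at most $M$ such points. The claim follows from Lemma~\ref{lem:valence}(2) and from the case $g=t$.

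\medskip

We now define $a$ and $b$. Take $q_{j+1},\dots,q_N$ over $k$ as in \eqref{eq:Delta}, and let $dq$ be the wedge product of their differentials. For index sets $I$ and $J$ of sizes $j$ and $j-1$, let $\omega_I$ and $\omega_J$ be the corresponding wedge products of forms from $\Omega$, and write
\[
dq\wedge\omega_I=a_I\,dz_1\wedge\dots\wedge dz_N,\qquad dq\wedge\omega_J\wedge dt=b_J\,dz_1\wedge\dots\wedge dz_N .
\]
The $a_I$ and $b_J$ are polynomials over $k$ of degree at most $Nd$. By (R3), $dF$ is injective on the tangent space of $W$ at some smooth point, and hence so is $\Omega$. Thus $a=(a_I)_I$ does not vanish identically on $W$, and it is admissible on $Z$.

Fix an irrational $s$ and $z\in Z_s$, and put $\tau=t(z)$. Then $\Delta_W(z)\ne0$ and $a(z)\ne0$. Up to a common nonzero factor, $a_I(z)$ and $b_J(z)$ are the values of $\omega_I$ and $\omega_J\wedge dt$ on a basis of $T_zW$. Choose $I$ with $|a_I(z)|$ maximal. By Cramer's rule, on $T_zW$ all forms in $\Omega$ are $\cO_\UU$-linear combinations of the $\omega_i$ with $i\in I$. Writing $dt=\sum_{i\in I}c_i\omega_i$ on $T_zW$, we find $|b(z)|=|a(z)|\max|c_i|$. Since $\Omega$ controls $F$, this means that
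\begin{equation}\label{eq:dual}
\frac{|b(z)|}{|a(z)|}=\max_{0\ne v\in T_zW}\frac{|dt(v)|}{|dF(v)|}.
\end{equation}

We also have
\begin{equation}\label{eq:phiF}
|\varphi(z)|=|F(z)| .
\end{equation}
Indeed, $Z$ is defined over $k'=k_{(\ell_1,\dots,\ell_{j-1})}$, so $F(z)$ has coordinates in $k'_\tau$. This field has the same residue field as $k'$, so $\ell_j$ is generic over it.

\medskip\noindent\emph{Claim 2.} The tuple $b$ is admissible, and \eqref{eq:upper} holds.
\medskip

Let $\partial$ be the derivation $\tau\,\partial/\partial\tau$ of the completion of $k_\ell(\tau)$. The point $z$ has degree at most $\delta$ over this field. The vector $v=\partial z$ lies in $T_zW$ and satisfies $dt(v)=\tau$. By Lemma~\ref{lem:der} and \eqref{eq:phiF},
\[
|dF(v)|=|\partial(F(z))|\le\delta^2|\varphi(z)|.
\]
Now \eqref{eq:dual} gives $b(z)\ne0$ and \eqref{eq:upper}. As $Z_s$ meets each component of $Z$, the tuple $b$ is admissible.

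\medskip\noindent\emph{Claim 3.} Inequality \eqref{eq:lower} holds.
\medskip

Here we differentiate with respect to the coefficients $\ell_{ih}$ of the linear forms. Suppose that $\gamma=\varphi(z)$ satisfies $\slope|\gamma|\ne0$. Then $\gamma$ is free over $k_\ell$, and $(\ell,\gamma)$ is free over $k$. Let $E$ be the completion of $k(\ell,\gamma)$. The analytic set
\[
\Sigma=\{z'\in W\cap D^N(1)\mid\ell_1F=\dots=\ell_{j-1}F=0,\ \ell_jF=\gamma\}
\]
is defined over $E$, contains $z$, and is contained in $Z$. The values of $t$ on $\Sigma$ are zeros of $\chi_\varphi(t,\gamma)$, so $\Sigma$ is finite. By (R1), $z$ is algebraic over $E$, and the conjugates of $\tau$ over $E$ are zeros of $\chi_\varphi(t,\gamma)$. They have norm $\exp(s)$, whence
\[
[E(\tau):E]\le\nu_\varphi(s).
\]

By \eqref{eq:phiF} we can choose $h$ with $|F_h(z)|=|\gamma|$. For $1\le i\le j$, let $\partial_i$ be the partial derivative $\partial/\partial\ell_{ih}$ on $k(\ell,\gamma)$. By freeness it satisfies $|\partial_ix|\le|x|$, and it extends to $E$. Put $v_i=\partial_iz\in T_zW$. Lemma~\ref{lem:der} gives
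\[
|dt(v_i)|=|\partial_i\tau|\le\nu_\varphi(s)^2|\tau| .
\]
Applying $\partial_i$ to the equations of $\Sigma$, we get
\[
\ell_i\,dF(v_i)=-F_h(z),\qquad\ell_{i'}\,dF(v_i)=0\quad\text{for } i'\ne i .
\]
So the $v_i$ form a basis of $T_zW$, and each $v=\sum c_iv_i$ satisfies
\[
|dF(v)|\ge|\gamma|\max|c_i|,\qquad|dt(v)|\le\nu_\varphi(s)^2|\tau|\max|c_i| .
\]
Together with \eqref{eq:dual}, this proves Claim~3.

\medskip

Proposition~\ref{prop:rolle} now applies. Take $\sigma=\min(1,-\frac13\log\rho)$. By Lemma~\ref{lem:valence}(1), the set \eqref{eq:system} has at most $49M^2/\sigma^2$ isolated points. Since $\kappa_j=4(\kappa_{j-1}+1)$, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
On $\UU^N$, with coordinates $(x,y)$, consider
\[
\xi_h=\frac\partial{\partial x_h}+\sum_iP_{ih}\frac\partial{\partial y_i},\qquad\omega_i=dy_i-\sum_hP_{ih}\,dx_h,\qquad \Omega=(\omega_i)_i .
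\]
The $\xi_h$ need not commute, so we pass to the integrability locus, as in \cite{GK}. Let $\mathfrak a\subset\UU[x,y]$ be the ideal generated by the polynomials $[\xi_h,\xi_{h'}]y_i$ and all their iterated derivatives along $\xi_1,\dots,\xi_n$. It vanishes on the graph of $f$, and the $\xi_h$ induce commuting derivations modulo $\mathfrak a$. It is generated in degree at most some $\alpha'\ge\alpha$ depending only on $N$ and $\alpha$. To see this, treat the coefficients of the $P_{ih}$ as indeterminates over $\QQ$, apply Hilbert's basis theorem, and specialize.

Choose $R\in p^\QQ$ with $\rho^{-1/2}r\le R<r_p$. With $\xi^\beta=\xi_1^{\beta_1}\cdots\xi_n^{\beta_n}$, put
\[
F_i=\sum_{\beta\in\NN^n}\frac{(-x)^\beta}{\beta!}\,\xi^\beta y_i\qquad(1\le i\le m).
\]
The polynomials $\xi^\beta y_i$ have coefficients in $\cO_\UU$. Hence $F$ converges on $D^N(R)$, and the entries of $\partial F/\partial y-\mathrm{Id}$ have norm at most $R<1$ there. Moreover, if $e_h$ is the $h$-th unit vector, then
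\[
\xi_hF_i=\sum_\beta\frac{(-x)^\beta}{\beta!}\big(\xi_h\xi^\beta y_i-\xi^{\beta+e_h}y_i\big),
\]
which vanishes on the zero set of $\mathfrak a$. At the points of that set we thus have $dF=(\partial F/\partial y)\,\Omega$, so $\Omega$ controls $F$ on it. It also follows that $F(x,f(x))$ is constant, with value $F(0)=0$. By the implicit function theorem, the zero set of $F$ agrees with the graph of $f$ near each point of the graph.

Let $V$ be the algebraic set defined by $\mathfrak a$ and the $G_i$. Each isolated solution $x\in D^n(r)$ gives an isolated zero $(x,f(x))$ of $F$ on $V\cap D^N(r)$. By B\'ezout's inequality, the degrees of the components of $V$ have sum at most $\max(d,\alpha')^N$. Apply Theorem~\ref{thm:controlled} to each component, and note that $N(\kappa_N+1)\le4^{N+1}N$.
\end{proof}

\section{Geometry of sets definable with Noetherian functions}\label{sec:definable}

From now on, $K\subset\CC_p$ is a finite extension of $\QQ_p$. In this section we reduce arbitrary first order formulas to equations which satisfy B\'ezout bounds.

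\subsection{The structure and its basic sets}

\begin{defn}
A function $\phi\colon\cO_K^n\to K$ is \emph{locally Noetherian} if, for each $v\in\cO_K^n$, the function $\phi(v+x)$ is given near $x=0$ by a Noetherian germ with coefficients in $K$. We write $\KN$ for the expansion of the field $K$ by constants for its elements and by the graphs of all locally Noetherian functions.
\end{defn}

By compactness of $\cO_K^n$, this is a reduct of the subanalytic structure on $K$, which is one of the main examples of Hensel minimality \cite{CHR}.

\begin{example}
Any Noetherian germ over $K$, restricted to a small polydisc and extended by zero, is locally Noetherian. The exponential on its domain of convergence in $K$ and the logarithm on $\cO_K^\times$ are definable in $\KN$. So are, locally, the horizontal sections of an algebraic vector bundle with integrable connection on a smooth $K$-variety. Unipotent connections give iterated Coleman integrals, and Gauss--Manin connections give period maps.
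\end{example}

A \emph{restricted Noetherian function} on $D^N(1)$ is a polynomial in $z$ and $f(p^2z)$, where $f$ is a normalized chain. Since $p^{-2}\le r_p/2$, Theorem~\ref{thm:bezout} applies to systems of such functions on all of $D^N(1)$.

\begin{defn}[Sub-Noetherian sets]
A subset of $\UU^n$ is \emph{sub-Noetherian} if it is a finite union of sets of the form
\begin{equation}\label{eq:subN}
\pi\big(\{z\in D^N(1)\mid g_1(z)=\dots=g_s(z)=0,\ h(z)\ne0\}\big),
\end{equation}
where $\pi\colon\UU^N\to\UU^n$ is affine and $g_1,\dots,g_s,h$ are restricted Noetherian.

Let $\cW_n$ be the set of convergent power series $f$ over $K$ in $n$ variables such that each partial derivative of $f$, of any order $\ge0$, has sub-Noetherian graph over some polydisc $D^n(r)$. The radius may depend on the derivative.
\end{defn}

Polydiscs are sub-Noetherian. The class is closed under finite unions, products, projections and intersections with Zariski constructible sets, and hence under finite intersections. So it contains each set defined by a positive existential formula in sub-Noetherian and constructible conditions, provided that all variables are restricted to polydiscs.

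\begin{defn}[Basic sets]\label{defn:basic}
Let $N\ge n$ and $e\ge1$. Take $f_i,g_i\in\cW_{i-1}$ for $n<i\le N$, finitely many $h_l\in\cW_N$ and $\lambda_l\in K$, and $v\in\cO_K^n$. Let $0\neq\varepsilon\in\cO_K$ be such that all these series converge on the polydisc of radius $|\varepsilon|$ and have sub-Noetherian graphs over it. The associated \emph{basic set} consists of the points $v+(z_1,\dots,z_n)$, where $z\in K^N$ satisfies $|z|\le|p\varepsilon|$ and
\[
g_i(z_{<i})\ne0,\qquad g_i(z_{<i})\,z_i=f_i(z_{<i}),\qquad h_l(z)\in\lambda_l(K^\times)^e
\]
for all $i$ and $l$. Here $(K^\times)^e$ is the group of $e$-th powers, and for $\lambda_l=0$ the last condition is an equation.
\end{defn}

\begin{thm}[Decomposition into basic sets]\label{thm:basic}
Each subset of $\cO_K^n$ definable in $\KN$ is a finite union of basic sets.
\end{thm}

The proof is in Subsection~\ref{ssec:elim}. We first record how Theorem~\ref{thm:bezout} passes to sub-Noetherian sets. For an analytic set $Y\subset D^N(1)$, let $\deg Y$ be the supremum of the numbers of isolated points of $Y\cap L$, over all affine subspaces $L\subset\UU^N$.

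\begin{lem}\label{lem:degree}
\begin{enumerate}
\item Let $Y\subset D^N(1)$ be analytic, and let $Y_j$ be the union of its components of dimension $j$. The rank $\delta$ given by {\rm(R2)} for $Y_j$ is at most $\deg Y$. In particular, $Y$ has at most $(N+1)\deg Y$ components.
\item For each sub-Noetherian set $S$ there are $c$ and $\kappa$ such that $S\cap V$ has at most $c\,d^\kappa$ isolated points, whenever $V$ is defined by polynomials of degree at most $d$ and $d\ge 1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The other components of $Y$ meet $Y_j$ in dimension less than $j$. So a general fiber of $Y_j\to D^j(1)$ avoids them, and its $\delta$ points are isolated in the corresponding linear section of $Y$.

(2) We may assume that $S$ is given by \eqref{eq:subN}. Let $Y$ be the intersection of the zero set of the $g_i$ with $\pi^{-1}(V)$. By Theorem~\ref{thm:bezout} and (1), the number of components of $Y$ is polynomially bounded in $d$. Let $x$ be isolated in $S\cap V$, and write $x=\pi(z)$ with $z\in Y$ and $h(z)\ne0$. Then $\pi$ has the constant value $x$ near $z$ on $Y$, and hence on a component of $Y$.
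\end{proof}

\subsection{Weierstrass division}

\begin{lem}\label{lem:weier}
The $\cW_n$ are $K$-algebras containing all Noetherian germs over $K$. They are closed under derivatives, substitution of series without constant term, inversion of series with nonzero constant term, implicit functions, and Weierstrass preparation and division. Each $\cW_n$ is a noetherian local ring whose maximal ideal is generated by the variables.
\end{lem}

\begin{proof}
Derivatives of Noetherian germs are Noetherian, and each Noetherian germ becomes a restricted Noetherian function after scaling. On a small polydisc, the graph of a sum, product, composite, inverse or implicit function has an evident existential definition. Its derivatives are rational expressions in derivatives of the given series, with denominators not vanishing at the origin. This settles everything up to preparation and division.

For these we use the classical reduction to the generic polynomial $P_a(t)=t^e+a_1t^{e-1}+\dots+a_e$. Let $g(x,t)\in\cW_{n+1}$, and divide in the ring of convergent series:
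\begin{equation}\label{eq:division}
g(x,t)=Q(x,t,a)P_a(t)+\sum_{i=1}^eR_i(x,a)t^{e-i}.
\end{equation}
Let $\Res$ denote the coefficient of $w^{-1}$ in the Laurent expansion on a small circle $|w|=r$. Take $(x,t,a)$ so small that $t$ and the roots of $P_a$ lie inside this circle. Then
\[
Q(x,t,a)=\Res\frac{g(x,w)}{(w-t)P_a(w)} .
\]
So each derivative of $Q$ is a finite linear combination of functions
\[
\Res\frac{w^i\,\partial_x^\beta g(x,w)}{(w-t)^jP_a(w)^l}.
\]
Such a function is the sum of the residues at the roots of the denominator. There are finitely many patterns of coincidence among these roots. For each pattern, the sum is a rational expression in the distinct roots and in the values there of finitely many derivatives of $g$. Quantifying over the roots and these values shows that the graph is sub-Noetherian. Thus $Q$ lies in $\cW_{n+1+e}$, and then the $R_i$ lie in $\cW_{n+e}$.

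Now suppose that $g(0,t)$ has order $e$. Then $R_i(0)=0$ and $Q(0)\ne0$. Differentiating \eqref{eq:division} shows that the matrix $(\partial R_i/\partial a_j)(0)$ is triangular with diagonal entries $-Q(0)$. Hence the equations $R_i=0$ have a solution $a(x)$ with entries in $\cW_n$, which gives preparation for $g$. To divide another series by $g$, divide it by $P_a$ and substitute $a(x)$. The last assertion follows from division by the usual induction on $n$.
\end{proof}

\begin{lem}\label{lem:flat}
Each $f(x,y)\in\cW_{n+m}$ is a finite sum $\sum_iu_i(x)g_i(x,y)$, with $u_i\in\cW_n$ and $g_i\in\cW_{n+m}$, such that the $g_i(0,y)$ are linearly independent over $K$.
\end{lem}

\begin{proof}
The coefficients of $f$, as a series in $y$, lie in $\cW_n$. Let $(u_i)_i$ be a minimal system of generators of the ideal $J$ which they generate. Modulo any power of the maximal ideal of $\cW_{n+m}$, the series $f$ lies in $J\cW_{n+m}$. So $f=\sum u_ig_i$ by Krull's intersection theorem. If the $g_i(0,y)$ were dependent, a $K$-linear change of generators would give $g_1(0,y)=0$. Then $J\subset(x)u_1+(u_2,u_3,\dots)$, which contradicts minimality by Nakayama's lemma.
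\end{proof}

\subsection{Proof of Theorem \ref{thm:basic}}\label{ssec:elim}

Let $K^*$ be a $(2^{\aleph_0})^+$-saturated elementary extension of the subanalytic structure on $K$. Let $\mu$ be the set of elements of $K^*$ smaller in norm than all elements of $K^\times$. This is the maximal ideal of the finest equicharacteristic zero coarsening. By local compactness of $K$, each element of $K^*$ has the form $v+c$ or $1/c$ with $v\in K$ and $c\in\mu$. Each $f\in\cW_n$ defines a function $\mu^n\to f(0)+\mu$.

For $u,u'\in K^*$, write $u\sim u'$ if both are zero, or if both are nonzero and $u/u'$ is an $e$-th power for all $e\ge1$. Note that $u\sim1$ for $u\in1+\mu$, and that each coset of $e$-th powers in $K^*$ has a representative in $K$. We use Macintyre's quantifier elimination \cite{Mac,PR} in the following form: two tuples $u,u'$ have the same type over $K$ in the language of rings if $P(u)\sim P(u')$ for all polynomials $P$ over $K$.

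For $a,a'\in\mu^n$, write $a\approx a'$ if $f(a)\sim f(a')$ for all $f\in\cW_n$. The map $f(a)\mapsto f(a')$ is then elementary over $K$ in the language of rings. In particular, if $g(a)\ne0$ and $f(a)/g(a)\in\mu$, the same holds at $a'$.

A \emph{prolongation} of $a$ is a tuple $b\in\mu^N$ starting with $a$, together with series $f_i,g_i\in\cW_{i-1}$ such that $g_i(b_{<i})\ne0$ and $b_i=f_i(b_{<i})/g_i(b_{<i})$ for $n<i\le N$. Write $a\equiv a'$ if, for each prolongation $b$ of $a$, the same series define a prolongation $b'$ of $a'$ with $b\approx b'$. In that case $b\equiv b'$. By the previous paragraph and induction on $N$, the relation $\equiv$ is symmetric.

\begin{lem}[Back and forth]\label{lem:baf}
If $a\equiv a'$ and $c\in\mu^m$, there is $c'\in\mu^m$ with $(a,c)\equiv(a',c')$.
\end{lem}

\begin{proof}
We first find $c'$ with $(a,c)\approx(a',c')$, by induction on $m$. The case $m=0$ is trivial. By saturation, it suffices to achieve $f(a,c)\sim f(a',c')$ for finitely many given $f\in\cW_{n+m}$.

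Write such an $f$ as in Lemma~\ref{lem:flat}. If all $u_i(a)$ vanish, then so do all $u_i(a')$, and we discard $f$. Otherwise, say that $u_1(a)$ has the largest norm, and write $u_i(a)/u_1(a)=v_i+w_i$ with $v_i\in K$ and $w_i\in\mu$. Then $(a,w)$ is a prolongation of $a$; let $(a',w')$ correspond to it. Put
\[
\tilde f(x,z,y)=\sum_i(v_i+z_i)\,g_i(x,y).
\]
On $\mu^m$ we have $f(a,y)=u_1(a)\tilde f(a,w,y)$, and likewise for $(a',w')$. Also $\tilde f(0,0,y)\ne0$, because $v_1=1$. So after prolonging $a$ and $a'$, we may assume that $f(0,y)\ne0$ for each given $f$.

After a $K$-linear change of $y$, all these series are regular in $y_m$. Units have constant $\sim$-class on infinitesimals. By Lemma~\ref{lem:weier}, we may therefore assume that each $f$ lies in $\cW_{n+m-1}[y_m]$. By induction there is $c'_{<m}$ with $(a,c_{<m})\approx(a',c'_{<m})$. By saturation, the associated elementary map in the language of rings extends to $c_m$. The image $c'_m$ of $c_m$ lies in $\mu$ and is as required.

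Now let $(a,c,w)$ be any prolongation of $(a,c)$. By the first part there is $(c',w')$ with $(a,c,w)\approx(a',c',w')$. The equations and inequations defining $w$ carry over, so $(a',c',w')$ is the corresponding prolongation of $(a',c')$. Finitely many prolongations can be concatenated into one. By saturation, a single $c'$ works for all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
For $a\equiv a'$, consider the map which fixes $K$, sends $v+a_i$ to $v+a_i'$ for $v\in K$, and sends $1/a_i$ to $1/a'_i$ if $a_i\ne0$. It preserves equality and the graphs of addition, multiplication and all locally Noetherian functions. Indeed, each instance of these relations amounts to the vanishing of an element of $\cW_n$ at $a$. By Lemma~\ref{lem:baf}, these maps form a back-and-forth system, so they are elementary in the language of $\KN$.

Let $X\subset\cO_K^n$ be definable, and let $X^*$ be its extension to $K^*$. Take $x=v+a\in X^*$ with $v\in\cO_K^n$ and $a\in\mu^n$. Consider all basic sets $B$ built from $v$, the series defining some prolongation $b$ of $a$, finitely many power conditions satisfied by $b$, and any sufficiently small $\varepsilon$. They are subanalytic, $x\in B^*$ for each of them, and the intersection of any two contains a third. A point lying in all $B^*$ has the form $v+a'$ with $a\equiv a'$, so it lies in $X^*$. By saturation, one of these sets $B$ is contained in $X$.

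Thus $X^*$ is covered by the extensions of the basic sets contained in $X$. There are at most $2^{\aleph_0}$ basic sets, so by saturation finitely many suffice.
\end{proof}

\section{Diophantine application: Wilkie's conjecture over $p$-adic fields}\label{sec:counting}

We now count algebraic points on definable sets. The induction over algebraic varieties follows the scheme of \cite{BN,BCN}. As in \cite{BK}, Noether normalization takes the place of the parametrizations used in \cite{CCL,CFL,CHRV}. The auxiliary polynomials come from the box principle, as in Wilkie's treatment of the Pila--Wilkie theorem \cite{Wil}.

\subsection{}

\begin{defn}
For $X\subset\UU^n$, let $X(g,H)$ be the set of $x\in X$ with $[\QQ(x):\QQ]\le g$ whose coordinates have absolute multiplicative Weil height at most $H$.

Let $X\subset K^n$. Following \cite{CCL}, $X^\trans$ is obtained from $X$ by removing all semi-algebraic subsets of $X$ of constant local dimension $1$. Given an irreducible $K$-variety $W\subset\AA^n$, call $x\in X$ \emph{$W$-interior} if it is a smooth point of $W$ and $X$ contains a neighborhood of $x$ in $W(K)$.
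\end{defn}

A $W$-interior point lies in $X^\trans$ only if $W$ is that point. So the first assertion of the next theorem implies the second.

\begin{thm}[Wilkie's conjecture for $\KN$]\label{thm:wilkie}
Let $X\subset K^n\times K^{n'}$ be definable in $\KN$. There are $c$ and $\kappa$ such that the following holds for all $y\in K^{n'}$, $g\ge1$ and $H\ge3$. There are irreducible $K$-varieties $W_i\subset\AA^n$ with $\sum_i\deg W_i\le c(g\log H)^\kappa$, such that each point of $X_y(g,H)$ is a $W_i$-interior point of $X_y$ for some $i$. In particular,
\[
\#X_y^\trans(g,H)\le c\,(g\log H)^\kappa .
\]
\end{thm}

\begin{addendum}[Uniformity]\label{add:uniform}
Let $f$ be a normalized chain over $K$ of length $m$ and degree $\alpha$ in $n$ variables. Let $X\subset(p^3\cO_K)^n$ be the zero set of finitely many polynomials over $K$ of degree at most $d$ in $x$ and $f(x)$, with $d\ge1$. Then the conclusions hold for $X$ with the bound $c(dg\log H)^\kappa$, where $c$ and $\kappa$ depend only on $n$, $m$ and $\alpha$. They do not depend on $p$, on $K$, or on any coefficients.
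\end{addendum}

\begin{example}
A standard construction (compare \cite{BCN}) shows that Theorem~\ref{thm:wilkie} fails for subanalytic curves. Take integers $0<H_1<H_2<\cdots$ and put $f(x)=\sum_ip^{iH_i}\prod_{j=1}^{H_i}(x-j)$. This function is entire and not a polynomial, so its graph over $\ZZ_p$ equals its own transcendental part. At $1,\dots,H_{i+1}$ it agrees with an integer polynomial depending only on $H_1,\dots,H_i$. If the $H_i$ grow fast enough, the number of rational points of height at most $H$ on the graph is not bounded by any power of $\log H$.
\end{example}

\begin{lem}[Interpolation]\label{lem:interp}
Let $Y\subset D^N(1)$ be analytic with $\deg Y\le\Lambda$, where $\Lambda\ge1$. Let $\pi\colon\UU^N\to\UU^m$ be affine with coefficients in $\cO_\UU$, and let $m,g\ge1$ and $H\ge3$. Let $S$ be a finite set of points $z\in Y$ with
\[
|z|\le|p|,\qquad\dim_zY<m,\qquad\pi(z)\in\UU^m(g,H).
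\]
Then $\pi(S)$ lies in the zero set of a nonzero polynomial over $\ZZ$ of degree at most $c\,\Lambda^Ng^{2m-1}(\log H)^{m-1}$, where $c$ depends only on $m$.
\end{lem}

\begin{proof}
Let $u\ge1$ be an integer and put $T=m\Lambda^Nu^{m-1}$. We claim that there is a space $E$ of functions $S\to\UU$, of dimension at most $T$, such that each polynomial in $\cO_\UU[z]$ is within $p^{-u}$ of an element of $E$ on $S$.

Partition $S$ into subsets of the sets $Y_j$ of Lemma~\ref{lem:degree}, for $j<m$, and treat each part separately. Choose coordinates for $Y_j$ as in (R2), with rank $\delta\le\Lambda$. For $i>j$, the characteristic polynomial of $z_i$ is monic of degree $\delta$. Its coefficients lie in the Tate algebra in $z_1,\dots,z_j$, because that ring is normal. They have norm at most $1$, because $|z_i|\le1$ on $Y_j$. By division, each element of $\cO_\UU[z]$ agrees on $Y_j$ with a polynomial of degree less than $\delta$ in each of $z_{j+1},\dots,z_N$, with coefficients in $\cO_\UU\langle z_1,\dots,z_j\rangle$. Dropping the terms of degree at least $u$ in these coefficients changes the values on $S$ by at most $p^{-u}$. At most $\Lambda^Nu^{m-1}$ monomials remain, which proves the claim.

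Choose a basis of $E$ and a maximal minor of largest norm in its matrix of values. By Cramer's rule, the corresponding set $S_0\subset S$, of size at most $T$, satisfies $\max_S|h|=\max_{S_0}|h|$ for all $h\in E$. So if $P\in\ZZ[X_1,\dots,X_m]$ vanishes on $\pi(S_0)$, then
\begin{equation}\label{eq:small}
|P(a)|\le p^{-u}\qquad\text{for all }a\in\pi(S).
\end{equation}

Let $L\ge1$ be an integer and put $B=\lceil5L^mH^{2mgL}\rceil$. Consider integer polynomials $P$ of degree less than $L$ in each variable, with coefficients in $[-B,B]$. For $a\in\pi(S)$, let $q_a\le H^{mg}$ be the product of the leading coefficients of the minimal polynomials of the $a_i$ over $\ZZ$. The complex conjugates of the $a_i$ have modulus at most $H^g$. So $q_a^LP(a)$ is an algebraic integer whose conjugates have modulus at most $B^2/5$.

Two distinct algebraic integers differ by at least $1$ in some complex embedding. Dividing $\CC$ into squares of side $1/2$, we see that $P(a)$ takes at most $B^{4g}$ values as $P$ varies. Suppose that
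\begin{equation}\label{eq:box}
L^m\ge4gT .
\end{equation}
Then two of the $(B+1)^{L^m}$ polynomials with coefficients in $[0,B]$ agree on $\pi(S_0)$. Their difference $P$ is nonzero and satisfies \eqref{eq:small}.

If $P(a)\ne0$, then taking the norm of $q_a^LP(a)$ down to $\QQ$ gives $|P(a)|\ge B^{-2g}$. So $P$ vanishes on $\pi(S)$ if we take $u=\lfloor2g\log_2B\rfloor+1$. With this choice, $u\le c'g^2L\log H$ for some $c'=c'(m)$. Hence \eqref{eq:box} holds as soon as $L\ge4gm\Lambda^N(c'g^2\log H)^{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wilkie} and Addendum~\ref{add:uniform}]
Split $K^{n+n'}$ into open and closed pieces according to which coordinates have norm greater than $1$, and invert those coordinates. This preserves the degrees and heights of points and the notion of interior point. It changes the degrees of varieties by a bounded factor. So we may assume that $X\subset\cO_K^{n+n'}$, and by Theorem~\ref{thm:basic} that $X$ is basic.

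With the notation of Definition~\ref{defn:basic}, let $Y\subset D^N(1)$ consist of those $z$ for which $\varepsilon z$ satisfies the equations $g_iz_i=f_i$, and the equations $h_l=0$ for all $l$ with $\lambda_l=0$. This set is both analytic and sub-Noetherian. Put $\pi(z)=v+\varepsilon(z_1,\dots,z_{n+n'})$. Each point of $X$ has a lift $z\in Y$ with $|z|\le|p|$ and all $g_i(\varepsilon z_{<i})\ne0$.

\medskip\noindent\emph{Claim.} There are $c_1$ and $\kappa_1$, depending only on $X$, with the following property. Let $W\subset\AA^n$ be an irreducible $K$-variety of dimension $j\ge1$ and degree $d_W$. Then some polynomial over $K$ of degree at most $c_1(d_Wg\log H)^{\kappa_1}$, not identically zero on $W$, vanishes at all points of $X_y(g,H)\cap W$ which are not $W$-interior.
\medskip

Take $q_i$ and $\Delta_W$ as in \eqref{eq:Delta}, and put
\[
Y_W=Y\cap\pi^{-1}\big(\{x\mid q_i(x)=0\text{ for all }i\}\times\{y\}\big).
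\]
By Lemma~\ref{lem:degree}(2), $\deg Y_W$ is bounded by a polynomial in $d_W$, independently of $y$.

Let $x\in X_y\cap W$ satisfy $\Delta_W(x)\ne0$, and let $z$ be the lift of $(x,y)$. Near $z$, the equations $g_iz_i=f_i$ define the image of an analytic section $\sigma$ of $\pi$ with coefficients in $K$. So $\pi$ identifies the germ of $Y_W$ at $z$ with an analytic subgerm of $W\times\{y\}$ at $(x,y)$. The latter germ is smooth of dimension $j$. If $\dim_zY_W\ge j$, the two germs are therefore equal, and $\sigma(x',y)\in Y$ for all $x'\in W(K)$ near $x$. The remaining conditions in the definition of $X$ are open, so $x$ is $W$-interior.

Thus the points of $X_y(g,H)\cap W$ which are not $W$-interior and satisfy $\Delta_W\ne0$ have lifts with $\dim_zY_W<j$. They are finite in number by Northcott's theorem. Apply Lemma~\ref{lem:interp} to $Y_W$, these lifts, and $j$ coordinates of $\pi$ which are algebraically independent on $W$. The resulting polynomial $P$ does not vanish identically on $W$, and $P\Delta_W$ is as claimed.

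\medskip

Start with $W=\AA^n$. Whenever a variety $W$ of positive dimension has been constructed, add the $K$-irreducible components of its intersection with the hypersurface from the claim. The process ends after $n$ rounds. By B\'ezout's inequality, the sum of the degrees of all varieties constructed is at most $c(g\log H)^\kappa$. A point of $X_y(g,H)$ on one of these varieties is either interior for it, or lies on a variety of the next round. If it reaches dimension $0$, the variety is the point itself, and the point is interior for it. This proves the theorem.

For the addendum, take $\pi(z)=p^2z$, and let $Y\subset D^n(1)$ be defined by the given equations composed with $\pi$. Theorem~\ref{thm:bezout}, with $\rho=1/2$, bounds $\deg Y_W$ by a polynomial in $\max(d,d_W)$ which depends only on $n$, $m$ and $\alpha$. The constant in Lemma~\ref{lem:interp} does not depend on $p$ or $K$, and the rest of the proof is unchanged.
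\end{proof}

\section{Some questions}\label{sec:questions}

\subsection{}

The exponent in Theorem~\ref{thm:bezout} is exponential in $N$, partly because each use of Proposition~\ref{prop:rolle} squares the previous bound. Khovanskii's real Pfaffian bound has exponent $N$.

\begin{question}
Does Theorem~\ref{thm:bezout} hold with an exponent linear in $N$?
\end{question}

\subsection{}

The proof of Theorem~\ref{thm:basic} uses saturation, so we have no control on the constants in Theorem~\ref{thm:wilkie} for formulas with quantifiers. Over the reals, such control is the subject of sharp o-minimality \cite{BNZ}.

\begin{question}
Is there a sharp form of Hensel minimality, in which the size of a preparing set is polynomial in a suitable degree of the defining formula, and which holds for $\KN$?
\end{question}

\subsection{}

Lemma~\ref{lem:der} uses that $|p|\neq0$. Noether normalization, on the other hand, is available for point counting in all characteristics \cite{BK}.

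\begin{question}
Do polynomial B\'ezout bounds hold over $\mathbb F_q(\!(t)\!)$ for a natural class of analytic functions which includes the exponentials of Drinfeld modules?
\end{question}

\end{document}
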